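\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{itheo}{Theorem}
\renewcommand{\theitheo}{\Alph{itheo}}
\newtheorem{icoro}[itheo]{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem*{irema}{Remark}

\newcommand{\Z}{\mathbf Z}
\newcommand{\N}{\mathbf N}
\newcommand{\R}{\mathbf R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\gro}[3]{\langle #1,#2\rangle_{#3}}

\title{Positive theory of amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a finite system of equations over a free group has a solution as soon as it has one in every elementary amenable quotient. The analogous principle for finite quotients is known to be false. We then construct a two-generated, torsion-free, elementary amenable group with the same positive theory as a non-abelian free group. In particular, a positive sentence that holds in all amenable groups holds in all groups. As further applications, we prove that free groups are determined among finitely generated residually finite groups by their elementary amenable quotients, and that every group can be approximated by elementary amenable groups with bi-invariant metrics.
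\end{abstract}

\tableofcontents

\section{Introduction}

A sentence in the language of groups is \emph{positive} if it is built from equations using only conjunctions, disjunctions and quantifiers. Such a sentence imposes a uniform constraint on a group, for instance that it is metabelian, divisible, or of commutator width at most ten. Positive sentences are inherited by quotients, and by the work of Merzlyakov and Makanin \cite{Mer,Mak}, those that hold in one non-abelian free group hold in every group. These sentences are called \emph{trivial}, and a group has \emph{trivial positive theory} if it satisfies no others.

The classical source of such groups is negative curvature: examples include non-elementary hyperbolic groups, many groups acting on trees, and all acylindrically hyperbolic groups \cite{Sel,CGN,AF}. Coulon, Fournier-Facio and Ho \cite{CFH} recently showed that free subgroups are not necessary, by constructing torsion-free Tarski monsters with trivial positive theory. Their groups can be chosen to be non-amenable, but the method offers no way to make them amenable.

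As far as we know, it was open whether some non-trivial positive sentence holds in \emph{all} amenable groups. There was evidence in favour. Such a sentence exists for abelian groups, and also for locally finite groups, by a theorem of Nikolov and Segal \cite{NS}. Moreover, having non-trivial positive theory is preserved by extensions \cite[Theorem~G]{CGN}. We show that, nevertheless, amenability has no positive consequence at all.

\begin{itheo}\label{i:group}
There is a two-generated, torsion-free, elementary amenable group with trivial positive theory.
\end{itheo}

Following Segal \cite[Section~3.1]{Seg}, a word is \emph{silly} if it is trivial or its exponent sums are coprime. A silly word has width at most one in every group.

\begin{icoro}\label{i:width}
There is a finitely generated amenable group in which every word that is not silly has infinite width.
\end{icoro}

The bounded cohomology of an amenable group vanishes in every positive degree. Hence Theorem~\ref{i:group} also answers \cite[Question~9.4]{CGN}, which asks for a group with trivial positive theory and finite-dimensional second bounded cohomology. The examples in \cite{CFH} dealt with the exact part of that space.

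\medskip

Behind Theorem~\ref{i:group} lies a local-global principle for equations.

\begin{itheo}[Corollary~\ref{c:local}]\label{i:local}
A finite system of equations with coefficients in a finitely generated free group $F$ has a solution in $F$ if and only if it has a solution in every elementary amenable quotient of $F$.
\end{itheo}

Coulbois and Khelif \cite{CK} showed that this fails for finite quotients. Our next two applications concern other problems that are usually posed for finite groups. Remeslennikov asked whether a finitely generated residually finite group with the same finite quotients as the free group $F_n$ must be free; see \cite{Rei}. We prove the amenable version.

\begin{icoro}\label{i:rigid}
A finitely generated group that maps onto every $n$-generated elementary amenable group maps onto $F_n$. A finitely generated residually finite group with the same elementary amenable quotients as $F_n$ is isomorphic to $F_n$.
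\end{icoro}

A group is \emph{approximable} by a class of groups if it embeds in a metric ultraproduct of members of that class, equipped with bi-invariant metrics \cite{HR,NST}. Sofic groups are the motivating example. Nikolov, Schneider and Thom \cite{NST} proved that no non-trivial finitely generated perfect group is approximable by finite solvable groups.

\begin{icoro}\label{i:approx}
Every group is approximable by elementary amenable groups.
\end{icoro}

All of these statements follow from the next one, which is our main result. Its most important case is that of a free group $V$. Torsion is allowed because we need it to make the group in Theorem~\ref{i:group} finitely generated.

\begin{itheo}\label{i:lift}
Let $p$ be a prime, let $V$ be a finitely generated virtually free group whose finite subgroups are $p$-groups, and let $N_0$ be a normal subgroup of $V$. Let $L$ be a finitely generated group, and let $\ell_1,\dots,\ell_k\in L$ and $v_1,\dots,v_k\in V$.

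Then $V$ has a normal subgroup $N\subset N_0$, with $N_0/N$ elementary amenable, that has the following property. For every morphism $\varphi\colon L\to V/N$ sending each $\ell_i$ to $v_iN$, there is a morphism $\psi\colon L\to V$ that sends each $\ell_i$ to $v_i$ and agrees with $\varphi$ modulo $N_0$.
\end{itheo}

Theorem~\ref{i:lift} is modelled on the lifting theorem of \cite{CFH}, according to which morphisms from $L$ to a sufficiently good torsion-free small cancellation quotient of a torsion-free hyperbolic group always lift. We reach amenability by making larger and larger subgroups finite, and it is pointed out in \cite{CFH} that lifting fails once torsion is created. Our substitute is a dichotomy. A morphism to a deep Dehn filling either lifts, or allows us to pinch a complex for $L$ into simpler pieces.

This makes an induction possible. Suppose that a quotient $\Lambda$ of $V$ handles all simpler complexes. We build a sequence of fillings $V=G_0\twoheadrightarrow G_1\twoheadrightarrow\cdots$, all mapping onto $\Lambda$, whose direct limit is an extension of $\Lambda$ with locally finite kernel. A morphism to the limit is defined at some finite stage, and we lift it as far as we can. Either we reach $V$, or the complex breaks into pieces that $\Lambda$ takes care of. A further extension with abelian kernel removes the torsion that we have introduced.

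Several ingredients have earlier sources. Amenable limits of hyperbolic groups with a locally finite kernel, over $\Lambda=\Z$, were constructed by Olshanskii, Osin and Sapir \cite{OOS}. Making subgroups finite in order of increasing size is an idea from \cite{JS,AGM09}, and Wise's malnormal special quotient theorem \cite{Wis} allows us to keep going. The pinching argument comes from accessibility theory \cite{Dun,DP}, and the dichotomy is a relative of Dahmani's theorem on accidental parabolics \cite{Dah}.

\begin{irema}
By \cite{NS}, there is $k$ such that in a two-generated finite group, every element of the derived subgroup is a product of $k$ commutators. So in every locally finite group, $[x,y]^{2k}$ is a product of $k$ commutators for all $x$ and $y$. This is false in $F_2$ \cite{Cul}. Thus the abelian layers in our construction cannot be omitted. We do not know whether the locally finite ones can, that is, whether Theorem~\ref{i:local} holds for solvable quotients. The question of \cite{CGN} whether trivial positive theory forces exponential growth also remains open, since our example has exponential growth.
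\end{irema}

\paragraph*{Outline.}
Section~\ref{s:sc} collects the facts on Dehn fillings that we use, and replaces certain coarse equalities between Gromov products by exact ones. In Section~\ref{s:sys} we encode lifting problems by complexes and explain how to simplify them. The sequence of fillings is constructed in Section~\ref{s:tower}. In Section~\ref{s:lift} we prove the dichotomy and deduce Theorem~\ref{i:lift}. The applications to free groups are in Section~\ref{s:free}, and Theorem~\ref{i:group} is proved in Section~\ref{s:pos}.

\paragraph*{Conventions.}
Elementary amenable groups form the smallest class that contains finite and abelian groups and is closed under subgroups, quotients, extensions and directed unions. A group acting on a simplicial complex may permute the vertices of a simplex that it preserves. The closed $C$-neighbourhood of a set $Z$ is denoted by $Z^{+C}$.

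\section{Geometric small cancellation theory}\label{s:sc}

This section contains the two external tools of the paper, Theorems~\ref{t:sc} and~\ref{t:msqt}, followed by an elementary statement about separated subsets of hyperbolic spaces.

\subsection{Hyperbolic geometry}

We write $\gro xyz=\frac12\big(d(x,z)+d(y,z)-d(x,y)\big)$ for the Gromov product. We will use without comment that
\[
\gro xyz+\gro xzy=d(y,z)\qquad\text{and}\qquad \gro xyz\geq \gro xy{z'}-d(z,z').
\]
A metric space is \emph{$\delta$-hyperbolic} if all its points satisfy
\begin{equation}\label{e:four}
\gro xzt\geq\min\{\gro xyt,\gro yzt\}-\delta .
\end{equation}
If the space is geodesic, then $\gro xyz$ is the distance from $z$ to a geodesic $[x,y]$, up to an error of $4\delta$. A subset is \emph{$\alpha$-quasi-convex} if geodesics between its points stay in its $\alpha$-neighbourhood.

\subsection{Cone-off and fillings}\label{s:cone}

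Let $G$ act properly and co-compactly on a connected hyperbolic graph $X$. Let $Z_0$ be an unbounded quasi-convex subgraph whose stabilizer $P$ acts co-compactly on it. Assume that, for every $C$, the diameter of $Z_0^{+C}\cap gZ_0^{+C}$ is bounded independently of $g\in G\setminus P$. In particular, $P$ is quasi-convex and almost malnormal.

Some closed neighbourhood $W$ of $Z_0$ is strongly quasi-convex in the sense of \cite[Lemma~2.14]{Cou14}. We multiply the metric of $X$ by a constant so small that edges have length at most $1$, that $W\subset Z_0^{+1}$, and that the hyperbolicity constant of $X$ and the overlaps between translates of $W$ are below the thresholds of the small cancellation theorem in \cite[Section~6]{Cou14}.

The \emph{cone-off} $\dot X$ of radius $\rho$ is obtained by attaching a hyperbolic cone of radius $\rho$ along each translate of $W$. The inclusion $X\to\dot X$ is $1$-Lipschitz. The apices are pairwise at distance at least $2\rho$, and $\dot X\setminus X$ is the disjoint union of the open balls of radius $\rho$ around them. Two points of $X$ at distance $t<2\rho$ in $\dot X$ are at distance at most $\pi\sinh(t/2)$ in $X$. See \cite[Section~5]{Cou14} or \cite[Section~2.3]{CFH}.

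\begin{defi}
Let $R$ be a finite index normal subgroup of $P$ whose non-trivial elements move every point of $X$ by at least $10\pi\sinh\rho$. Let $\cN$ be its normal closure in $G$. We call $\bar G=G/\cN$ a \emph{filling of radius $\rho$}, and we set $\bar X=\dot X/\cN$.
\end{defi}

\begin{theo}\label{t:sc}
There are universal constants $\delta\geq1$ and $\rho_0\geq 10^4\delta$ such that the following hold for every filling of radius $\rho\geq\rho_0$.
\begin{enumerate}
\item\label{sc:hyp} The spaces $\dot X$ and $\bar X$ are geodesic and $\delta$-hyperbolic. The action of $\bar G$ on $\bar X$ is proper and co-compact, and $\cN$ acts freely on the complement of the apices in $\dot X$.
\item\label{sc:lift} Let $S\subset\bar X$ satisfy $\gro xyc>13\delta$ for all $x,y\in S$ and every apex $c$. Then each preimage of a point of $S$ lies in a unique subset of $\dot X$ that projects isometrically onto $S$.
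\item\label{sc:green} Let $y,y'\in X$ be distinct points in the same $\cN$-orbit. Then there are $g\in G$ and $h\in gRg^{-1}$ such that the apex $c$ of the cone over $gW$ satisfies, in $\dot X$,
\[
\gro y{y'}c=0\qquad\text{and}\qquad \gro{hy}{y'}c\geq\rho/30 .
\]
\end{enumerate}
\end{theo}

For the first item, see \cite[Sections~3 and~6]{Cou14}. The second is \cite[Lemma~4.17]{Cou18}; see also \cite[Proposition~3.21]{Cou14}. The third is the Greendlinger lemma for rotating families \cite[Section~5.1]{DGO}, with the constants of \cite[Section~2.6]{CFH}. All three are recalled in \cite[Section~2]{CFH} for torsion-free groups, but the original statements allow torsion.

The second tool is the malnormal special quotient theorem. Here, \emph{virtually special} means that a finite index subgroup is the fundamental group of a compact special cube complex. Such groups are residually finite, and they include finitely generated virtually free groups.

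\begin{theo}[{Wise \cite{Wis}; see also \cite{AGM16}}]\label{t:msqt}
Let $G$ be hyperbolic and virtually special, and let $P$ be an almost malnormal quasi-convex subgroup. There is a finite index subgroup $P'\subset P$ such that $G/\langle\!\langle R\rangle\!\rangle$ is hyperbolic and virtually special for every finite index normal subgroup $R$ of $P$ contained in $P'$.
\end{theo}

\subsection{Exact Gromov products}

If an apex lies near one leg of a geodesic triangle, then two of the sides pass at roughly the same distance from it. We will follow an apex through arbitrarily many triangles, so we cannot afford any error. The next statement removes it. It is in the spirit of canonical representatives \cite{RS} and of the modified projections of \cite{BBFS}.

\begin{prop}\label{p:exact}
Let $E$ be a $\delta$-hyperbolic metric space, let $\rho\geq1000\delta$, and let $\cC\subset E$ be a set of points pairwise at distance at least $2\rho$. There are symmetric functions $D_c\colon E\times E\to\R$, for $c\in\cC$, equivariant under the isometries that preserve $\cC$, with the following properties.
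\begin{enumerate}
\item\label{ex:close} $\min\{\gro xyc,\rho\}-2\delta\leq D_c(x,y)\leq\gro xyc$.
\item\label{ex:order} Let $c\neq c'$ satisfy $d(x,c)\leq d(x,c')$, and suppose that $\gro xyc$, $\gro xy{c'}$ and $\gro xz{c'}$ are at most $\rho/20$. Then
\begin{gather*}
d(x,c')\geq d(x,c)+\rho,\qquad d(y,c)\geq d(y,c')+\rho,\\
D_c(x,y)=D_c(x,z),\qquad D_c(y,z)\geq\rho-2\delta.
\end{gather*}
\item\label{ex:three} For each triple $x,y,z$, the following holds for all $c\in\cC$, apart from at most three \emph{exceptional} points, chosen equivariantly. If one of $D_c(x,y)$, $D_c(y,z)$, $D_c(z,x)$ is at most $\rho/25$, then it is equal to one of the other two.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $c\in\cC$, and write $|x|=d(c,x)$ and $\sigma=\rho/10$. Say that $b\in\cC\setminus\{c\}$ \emph{shields} $x\in E$ if $\gro xcb\leq\sigma$. Consider the graph on $E$ in which $b$ is joined to each point that it shields, and write $x\sim_cy$ if $x$ and $y$ lie in the same component.

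\medskip\noindent\emph{Claim.} Let $B$ be a finite connected subgraph, and let $b$ be a point of $B\cap(\cC\setminus\{c\})$ with $|b|$ minimal. Then $\gro xcb\leq\sigma+\delta$ for all $x\in B$.

\medskip
We induct on the size of $B$. Let $x\neq b$, let $B'$ be the component of $B\setminus\{b\}$ containing $x$, and let $u\in B'$ be adjacent to $b$. If $u$ shielded $b$, we would have $|b|\geq|u|+2\rho-2\sigma$, against minimality. So $b$ shields $u$, and we may assume that $x\neq u$. Then $B'$ has an edge, and by induction it contains $b'\in\cC\setminus\{c\}$ such that $\gro u{b'}c$ and $\gro x{b'}c$ are at least $|b'|-\sigma-\delta$. Since $\gro ubc\geq|b|-\sigma$ and $|b'|\geq|b|$, inequality \eqref{e:four} gives
\[
\gro uxc\geq|b'|-\sigma-2\delta\qquad\text{and}\qquad \gro b{b'}c\geq|b|-\sigma-2\delta .
\]
The second inequality and $d(b,b')\geq2\rho$ yield $|b'|-|b|\geq2\rho-2\sigma-4\delta$. Therefore
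\[
\gro uxb\geq\gro uxc-|b|\geq2\rho-3\sigma-6\delta>\sigma+\delta .
\]
As $\sigma\geq\gro ucb\geq\min\{\gro uxb,\gro xcb\}-\delta$, the claim follows.

\medskip
By the claim and \eqref{e:four}, distinct points $x\sim_cy$ satisfy $\gro xyc\geq 2\rho-\sigma-2\delta\geq\rho$. Set
\[
D_c(x,y)=\inf\{\gro{x'}{y'}c : x'\sim_cx,\ y'\sim_cy\}.
\]
Two applications of \eqref{e:four} give (\ref{ex:close}).

In the situation of (\ref{ex:order}), both $\gro cyx$ and $\gro{c'}yx$ are at least $d(x,c)-\rho/20$. Hence $\gro c{c'}x\geq d(x,c)-\rho/20-\delta$, that is, $\gro x{c'}c\leq\rho/20+\delta$. This gives the first inequality, and shows that $\gro xc{c'}\geq\rho$. By \eqref{e:four} at $c'$, the products $\gro yc{c'}$ and $\gro zc{c'}$ are then at most $\rho/20+\delta$. This gives the second inequality, and shows that $y\sim_cc'\sim_cz$. Thus $D_c(x,y)=D_c(x,z)$ and $\gro yzc\geq\rho$, which proves (\ref{ex:order}).

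For (\ref{ex:three}), say that $c$ \emph{belongs to $x$} if $\gro xyc$ and $\gro xzc$ are at most $\rho/20$, and similarly for $y$ and $z$. By (\ref{ex:order}), finitely many points belong to $x$. We declare the one farthest from $x$ to be exceptional, and do the same for $y$ and $z$. If one of the three values of $D_c$ is at most $\rho/25$, then by (\ref{ex:close}) and \eqref{e:four}, the point $c$ belongs to one of $x,y,z$. Unless it is exceptional, (\ref{ex:order}) applies.
\end{proof}

\section{Systems and patterns}\label{s:sys}

We now reformulate lifting problems as extension problems for equivariant maps. This enlarges the class of problems so that it is closed under pinching, at the cost of allowing finite vertex groups.

From here to the end of Section~\ref{s:lift}, $V$ is an infinite, finitely generated, virtually free group whose finite subgroups are $p$-groups, and $m$ is the largest order of such a subgroup. We fix a tree $T$ on which $V$ acts properly, co-compactly and without inversions.

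\subsection{Quotients and fixed points}

By a \emph{quotient} we mean, in Sections~\ref{s:sys} to~\ref{s:lift}, a group $G=V/N$ where $N$ is torsion-free. It acts on the graph $X_G=T/N$, whose fundamental group is $N$. The vertex stabilizers are $p$-groups of order at most $m$. If $H=V/N'$ is another quotient and $N\subset N'$, we write $G\succ H$; then $X_G\to X_H$ is a regular covering. We also set
\[
G^\sharp=V/[N,N].
\]
This group is always infinite. The following lemma is elementary Smith theory.

\begin{lemm}\label{l:smith}
Let $A$ be a finite subgroup of $G^\sharp$. Then $A$ has order at most $m$ and fixes a vertex of $X_G$. Moreover, any two points of $X_{G^\sharp}$ fixed by $A$ project to the same component of the fixed set of $A$ in $X_G$.
\end{lemm}

\begin{proof}
The group $A$ embeds in $G$, because $N/[N,N]$ is torsion-free. Given vertices $x,y$ of $X_{G^\sharp}$, with images $\bar x,\bar y$ in $X_G$, all paths from $x$ to $y$ project to the same chain $c(x,y)\in C_1(X_G;\Z)$. Since $C_1(X_G;\Z)$ is a permutation module, its first cohomology over $A$ vanishes. So there is a chain $\beta$ with $c(x,ax)=a\beta-\beta$ for all $a\in A$. Then $\bar x-\partial\beta$ is an $A$-invariant $0$-chain whose coefficients add up to $1$. Hence each Sylow subgroup of $A$ fixes a vertex of $X_G$. It follows that $A$ is a $p$-group, fixes a vertex, and has order at most $m$.

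Suppose that $A$ fixes $x$ and $y$, which we may take to be vertices. Then $c(x,y)$ is $A$-invariant. Let $Y$ be the component of the fixed set containing $\bar x$. The edges with exactly one endpoint in $Y$ are not fixed, so they fall into orbits of size divisible by $p$. Thus the coefficients of $\partial c(x,y)=\bar y-\bar x$ on $Y$ add up to $0$ modulo $p$, and $\bar y\in Y$.
\end{proof}

\subsection{Systems and their pieces}

\begin{defi}
A \emph{system} $\cK=(L,K,\varphi,\mu)$ over a quotient $G$ consists of:
\begin{itemize}
\item a group $L$ acting on a simplicial complex $K$ of dimension at most $2$, with finitely many orbits of simplices;
\item a morphism $\varphi\colon L\to G$ such that $\varphi(L_v)$ is finite for each vertex stabilizer $L_v$;
\item a $\varphi$-equivariant graph morphism $\mu\colon M\to X_G$, where $M$ is an invariant, possibly empty, union of closed edges of $K$, called the \emph{marked} edges.
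\end{itemize}
The system is \emph{small} if each $\varphi(L_v)$ has order at most $m$. If $G\succ H$, an \emph{$H$-solution} is a continuous equivariant map $K\to X_H$ that extends the projection of $\mu$.
\end{defi}

If $G'\succ G$, then a system over $G'$ projects to a system over $G$, with the same $L$ and $K$. We call the first a \emph{lift} of the second. They have the same $H$-solutions.

\begin{lemm}\label{l:tree}
A system over $V$ has an $H$-solution for every quotient $H$.
\end{lemm}

\begin{proof}
The stabilizer of a simplex has finite image in $V$, so its fixed set in $T$ is a non-empty subtree. Hence $\mu$ extends to an equivariant map $K\to T$, by induction on the skeleta of the barycentric subdivision. Project this map to $X_H$.
\end{proof}

A system is \emph{irreducible} if $K$ contains a triangle, the link of every vertex is connected, and $L$ permutes the components of $K$ transitively. In that case every edge lies in a triangle. For a general system, let $K^\nu$ be obtained from $K$ by splitting each non-isolated vertex into one copy for each component of its link. Each $L$-orbit of two-dimensional components of $K^\nu$ defines an irreducible system, which we call a \emph{piece} of $\cK$. The other components of $K^\nu$ are single vertices or single edges.

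\begin{lemm}\label{l:glue}
Let $\cK$ be a system over $G\succ H^{\sharp\sharp}$. If every piece of $\cK$ has an $H^\sharp$-solution, then $\cK$ has an $H$-solution.
\end{lemm}

\begin{proof}
By Lemma~\ref{l:smith}, every finite subgroup of $G$ fixes a vertex of $X_{H^\sharp}$. So the solutions of the pieces extend to an equivariant map $F\colon K^\nu\to X_{H^\sharp}$ that agrees with $\mu$ on marked edges: send each remaining unmarked component to a point fixed by its stabilizer. For the same reason, there is an equivariant map $u$ from the vertices of $K$ to $X_{H^\sharp}$ that agrees with $\mu$ on the vertices of $M$.

Let $v'$ be a vertex of $K^\nu$ above a vertex $v$ of $K$. Both $F(v')$ and $u(v)$ are fixed by $\varphi(L_{v'})$. By Lemma~\ref{l:smith}, their images in $X_H$ are joined by a path fixed by this group. Choose these paths equivariantly, and take the constant path when $v'$ lies on a marked edge. By the equivariant homotopy extension property, the projection of $F$ to $X_H$ can be deformed, relative to the marked edges, into an equivariant map that sends each $v'$ to the image of $u(v)$. This map descends to $K$.
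\end{proof}

\begin{defi}
Let $\cK$ be irreducible. We write $\mathrm H^1(\cK)$ for the first cohomology of the complex of $L$-invariant cochains on $K$ with values in $\Z/2$. The \emph{complexity} of $\cK$ is the pair $(t,b)$, where $t$ is the number of orbits of triangles and $b=\dim\mathrm H^1(\cK)$.
\end{defi}

We order complexities lexicographically. Since $b\leq3t$, each has finitely many predecessors.

\begin{rema}\label{r:sc}
When looking for solutions of an irreducible system, we may assume that $K$ is connected and simply connected. Indeed, replace $K$ by the universal cover of a component, and $L$ by the group of pairs formed by an element of $L$ preserving that component and a lift of its action. Deck transformations lie in the kernel of the new morphism $\varphi$. So this changes neither the solutions, nor the complexity, nor the orders of the groups $\varphi(L_v)$.
\end{rema}

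\subsection{Pinching along a pattern}

Let $\cK$ be irreducible. A \emph{pattern} \cite{Dun} is an invariant function $w$ from the edges of $K$ to $\N$ such that, for each corner $x$ of each triangle $xyz$, the number
\[
w_x=\tfrac12\big(w(xy)+w(xz)-w(yz)\big)
\]
is a non-negative integer. We draw it by placing $w(e)$ points in the interior of each edge $e$, and joining them in each triangle by disjoint arcs, with $w_x$ arcs across the corner at $x$. The components of the resulting graph are the \emph{tracks} of $w$.

\begin{defi}
A pattern is \emph{essential} if it is non-zero, it vanishes on marked edges, the stabilizer of each track has finite image under $\varphi$, and at each vertex there is a corner crossed by no arc.
\end{defi}

\begin{defi}
An irreducible system $\cK$ over $G$ can be \emph{simplified} if there is a system $\cK'$ over $G$ such that every piece of $\cK'$ has smaller complexity than $\cK$, and such that, for all $H$, if $\cK'$ has an $H$-solution then so does $\cK$.
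\end{defi}

\begin{prop}\label{p:pinch}
An irreducible system with an essential pattern can be simplified.
\end{prop}

\begin{proof}
Choose an essential pattern $w$ whose sum over the orbits of edges is minimal. We draw $2w$ as the boundary of a regular neighbourhood of $w$. The stabilizers of its tracks also have finite image. It cuts the edges of $K$ into \emph{segments}, and it cuts each triangle into one \emph{central region} and some corner triangles and bands.

Let $K'$ be the following simplicial complex. Its vertices are the vertices of $K$ and the tracks of $2w$. For each region, the vertices of $K'$ that touch it span a simplex. This simplex has dimension at most $2$, and at most $1$ unless the region is central. Marked edges are not cut, so they remain edges of $K'$, and we obtain a system $\cK'=(L,K',\varphi,\mu)$. There is an equivariant map $q\colon K\to K'$ that is constant on tracks and affine on segments: extend it over each region by coning to the barycentre of the corresponding simplex. Solutions of $\cK'$ pull back under $q$.

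Let $(t,b)$ be the complexity of $\cK$, and let $J$ be a piece of $\cK'$. It has at most $t$ orbits of triangles. Suppose that it has exactly $t$, so that every central region gives a triangle of $J$. We must show that $\dim \mathrm H^1(J)<b$. Note that $w$ defines a class $[w]\in \mathrm H^1(\cK)$.

\paragraph{The class $[w]$ is non-zero.}
Otherwise $w\equiv du$ modulo $2$, for an invariant function $u$ from the vertices of $K$ to $\Z/2$. This function extends to an invariant colouring of the complement of $w$ that changes across each arc. In particular, the vertices of $K'$ are coloured. The central region of a triangle with a corner at $x$ has colour $u(x)+w_x$, and so do its three vertices in $K'$. Since $J$ is connected modulo $L$, all central regions have the same colour, say $0$. At each vertex $x$ some corner has $w_x=0$, so $u=0$. Thus all the numbers $w_x$ are even, and $w/2$ is a pattern. Each track of $w/2$ is flanked by one or two tracks of $w$, so its stabilizer has finite image. Hence $w/2$ is essential, against minimality.

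\paragraph{Comparing the cohomology.}
Let $z$ be an invariant cocycle on $J$. Extend it by zero to a cocycle on $K'$, and pull it back to a cocycle $q^*z$ on $K$. This defines a linear map from the invariant cocycles on $J$ to $\mathrm H^1(\cK)/\langle[w]\rangle$, a space of dimension $b-1$. It suffices to show that its kernel consists of coboundaries.

Suppose that $q^*z+\varepsilon w\equiv du$, where $\varepsilon\in\Z/2$ and $u$ is invariant. For a segment $s$, set $\zeta(s)=z(q(s))+\varepsilon$ if $s$ meets $w$, and $\zeta(s)=z(q(s))$ otherwise; here $z(q(s))=0$ if $q(s)$ is a point. The values of $\zeta$ along an edge $e$ add up to $du(e)$. So $u$ extends uniquely to the endpoints of the segments in such a way that $du=\zeta$. The two segments bounding a corner triangle or a band have the same value of $\zeta$. Summing from the corner, we see that $u$ takes the same value at both ends of each arc of $2w$. Hence $u$ defines an invariant function on the vertices of $K'$. The segments bounding a central region do not meet $w$, so $z=du$ on $J$.
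\end{proof}

\section{Locally finite extensions}\label{s:tower}

The goal of this section is to approach an arbitrary quotient of $V$ by a sequence of deep fillings, up to a locally finite kernel. A filling of a quotient $G$ is always taken with respect to its action on $X_G$.

\begin{theo}\label{t:tower}
Let $\Lambda$ be an infinite quotient and let $\rho_1\geq\rho_0$. There is a finite or infinite sequence of quotients $V=G_0\succ G_1\succ\cdots$, with $G_i\succ\Lambda$ for all $i$, such that each $G_{i+1}$ is a filling of $G_i$ of radius at least $\rho_1$, and the kernel of $\varinjlim G_i\to\Lambda$ is locally finite.
\end{theo}

The difficulty is that each filling must preserve the quasi-convexity of infinitely many subgroups, namely those that will be made finite later on.

\subsection{Tame quotients}

Fix $\Lambda$, and let $G\succ\Lambda$. A \emph{sheet} of $X_G$ is a component of the preimage of a finite connected subgraph of $X_\Lambda$. The sheets over a given subgraph are permuted transitively by the deck group. A component of the intersection of two sheets is again a sheet.

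\begin{defi}
The quotient $G$ is \emph{tame} if it is hyperbolic and virtually special, and the following hold.
\begin{itemize}
\item[(T1)] The sheets of $X_G$ are uniformly quasi-convex.
\item[(T2)] For every $C$ there is $C'$ with the following property. If $Z_1,Z_2$ are sheets and $x,y\in Z_1^{+C}\cap Z_2^{+C}$ satisfy $d(x,y)>C'$, then some component of $Z_1\cap Z_2$ comes $C'$-close to both $x$ and $y$.
\end{itemize}
\end{defi}

The group $V$ is tame, since its sheets are subtrees of $T$.

\begin{prop}\label{p:step}
Let $G$ be tame, and let $Y_0\subset X_\Lambda$ be minimal among the finite connected subgraphs whose sheets in $X_G$ are infinite. For every sufficiently large $\rho$, there is a tame filling $\bar G\succ\Lambda$ of $G$, of radius $\rho$, in which the sheets over $Y_0$ are finite.
\end{prop}

\subsection{Sheets in the cone-off}

We fix $G$ and $Y_0$ as in Proposition~\ref{p:step}, and write $X=X_G$. Let $Z_0$ be a sheet over $Y_0$, and let $P$ be its stabilizer in $G$. The image of $P$ in $\Lambda$ preserves $Y_0$, so it is finite. The kernel of $P\to\Lambda$ is the deck group of $Z_0\to Y_0$, so $P$ acts co-compactly on $Z_0$.

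If a sheet $Z$ does not contain $Z_0$, then the components of $Z\cap Z_0$ are sheets over proper subgraphs of $Y_0$. By minimality, they have uniformly bounded diameter. Together with (T2), this gives the following.
\begin{itemize}
\item[$(*)$] For every $C$, the diameter of $Z^{+C}\cap gZ_0^{+C}$ is bounded, uniformly over all sheets $Z$ and all $g\in G$ such that $gZ_0\not\subset Z$.
\end{itemize}
If $gZ_0\subset Z_0$, then $gY_0=Y_0$ because $Y_0$ is finite, and hence $g\in P$. So $(*)$ places us in the setting of Section~\ref{s:cone}, whose notation we adopt.

Given $\rho$, only finitely many conjugacy classes of $P$ move some point of $X$ by less than $10\pi\sinh\rho$. As $P$ is residually finite, there is a filling $\bar G$ of radius $\rho$ for which $R$ lies both in the kernel of $P\to\Lambda$ and in the subgroup $P'$ of Theorem~\ref{t:msqt}. Then $\bar G\succ\Lambda$, the group $\bar G$ is hyperbolic and virtually special, and its sheets over $Y_0$ are finite. It remains to prove (T1) and (T2) for $\bar G$, when $\rho$ is large.

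For a sheet $Z$, let $\dot Z\subset\dot X$ be the union of $Z$ and of the cones over the sets $gW$ with $gZ_0\subset Z$.

\begin{lemm}\label{l:qc}
There is $\alpha$, independent of $\rho$ and $Z$, such that $\dot Z$ is $\alpha$-quasi-convex in $\dot X$.
\end{lemm}

\begin{proof}
All bounds in this proof are independent of $\rho$ and $Z$. Let $\tau\colon X\to Z$ be a nearest point projection. It is coarsely Lipschitz by (T1), and $(*)$ shows that $\tau(gW)$ has bounded diameter whenever $gZ_0\not\subset Z$. Define $\dot\tau\colon\dot X\to\dot Z$ to be the identity on $\dot Z$, and elsewhere to be the radial projection to $X$ followed by $\tau$. The radial projection of an apex can be any point in the base of its cone.

Let $a,b\in\dot X$ be at distance at most $1$. If $d(a,X)>1$, they lie in the same open cone, on which $\dot\tau$ is the identity or has bounded image. Otherwise their radial projections $a',b'$ are at distance at most $4$ in $\dot X$, hence at bounded distance in $X$. In that case $\dot\tau(a)$ and $\dot\tau(b)$ are at bounded distance from $\tau(a')$ and $\tau(b')$. So $\dot\tau$ is a coarsely Lipschitz retraction. Its image is therefore undistorted, and hence quasi-convex by the Morse lemma.
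\end{proof}

From now on, $\rho$ is large compared with $\alpha$ and $\delta$. Bars denote images in $\bar X$.

\begin{lemm}\label{l:key}
Let $Z$ be a sheet, let $x\in Z$, and let $y'\in X$ project into $\bar Z$. If $d_{\dot X}(x,y')\leq d_{\bar X}(\bar x,\bar y')+\rho/100$, then $y'\in Z$.
\end{lemm}

\begin{proof}
Suppose not. Choose $y\in Z\cap\cN y'$ whose distance to $y'$ in $\dot X$ is within $1$ of the infimum. Let $g$, $h$ and $c$ be given by Theorem~\ref{t:sc}(\ref{sc:green}). Then $d(hy,y')\leq d(y,y')-\rho/15$, so $hy\notin Z$. Now $h$ is a deck transformation of $X\to X_\Lambda$ that preserves $gZ_0$, so it preserves every sheet containing $gZ_0$. Therefore $gZ_0\not\subset Z$, and $d(c,\dot Z)\geq\rho$.

Lemma~\ref{l:qc} now gives $\gro xyc\geq\rho/2$. Since $\gro y{y'}c=0$, inequality \eqref{e:four} yields $\gro x{y'}c\leq\delta$. On the other hand,
\[
\gro{hx}{y'}c\geq\min\{\gro{hx}{hy}c,\gro{hy}{y'}c\}-\delta\geq\rho/30-\delta .
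\]
Thus $d(\bar x,\bar y')\leq d(hx,y')\leq d(x,y')-\rho/15+4\delta$, a contradiction.
\end{proof}

\subsection{Construction of the sequence}

\begin{proof}[Proof of Proposition~\ref{p:step}]
The sheets of $X_{\bar G}$ are the images of the sheets of $X$. The inclusion $X_{\bar G}\to\bar X$ is a quasi-isometry, so we may verify (T1) and (T2) with the metric of $\bar X$.

By Lemma~\ref{l:key}, two points of a sheet $\bar Z$ have preimages in $Z$ whose distance in $\dot X$ exceeds theirs by at most $1$. A geodesic between these preimages lies in $\dot Z^{+\alpha}$ and projects to a $(1,1)$-quasi-geodesic. Hence every geodesic of $\bar X$ with endpoints in $\bar Z$ stays within distance $\alpha_1$ of the image of $\dot Z$, where $\alpha_1$ depends only on $\alpha$ and $\delta$. That image lies within distance $\rho+1$ of $\bar Z$, so (T1) holds.

For (T2), let $\bar x,\bar y$ be far apart and $C$-close to two sheets $\bar Z_1,\bar Z_2$. Outside the balls of radius $C+\rho$ around its endpoints, a geodesic $[\bar x,\bar y]$ stays within distance $\alpha_1+100\delta$ of the images of $\dot Z_1$ and $\dot Z_2$. Any subsegment of length more than $2\rho$ meets $X_{\bar G}$. Moreover, a point of $X_{\bar G}$ that is close to a cone is close to its base. So, after moving $\bar x$ and $\bar y$ by at most $C+4\rho$, we may assume that they lie in $X_{\bar G}$ and are at distance less than $\alpha_2$ from both sheets, where $\alpha_2$ depends only on $\alpha$ and $\delta$. We take $\rho\geq100(4\alpha_2+1)$.

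Choose preimages $x,y\in X$ with $d_{\dot X}(x,y)\leq d(\bar x,\bar y)+1$. For $i=1,2$, choose $x_i,y_i\in X$ that project into $\bar Z_i$ and are $\alpha_2$-close to $x$ and $y$ respectively in $\dot X$. Let $Z_i$ be the sheet through $x_i$ that maps onto $\bar Z_i$. By Lemma~\ref{l:key}, it also contains $y_i$. So, in the metric of $X$, both $x$ and $y$ lie within $\pi\sinh(\alpha_2/2)$ of $Z_1$ and of $Z_2$, and they are far apart. By (T2) for $G$, some component of $Z_1\cap Z_2$ comes uniformly close to $x$ and $y$. Its image is a connected subset of $\bar Z_1\cap\bar Z_2$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:tower}]
Enumerate the finite connected subgraphs of $X_\Lambda$. Given a tame quotient $G_i$, let $Y$ be the first subgraph with infinite sheets, and stop if there is none. Apply Proposition~\ref{p:step} to a minimal such subgraph $Y_0\subset Y$ to obtain $G_{i+1}$. Finite sheets remain finite, and $Y$ has finitely many subgraphs. So the sheets over any given subgraph eventually become finite.

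A finitely generated subgroup of $\ker(V\to\Lambda)=\pi_1(X_\Lambda)$ is carried by a finite connected subgraph. Its image in $G_i$ acts freely on a sheet over that subgraph, so it is finite for large $i$.
\end{proof}

\section{Lifting morphisms}\label{s:lift}

We can now prove Theorem~\ref{i:lift}. We first treat a single filling, then combine Sections~\ref{s:sys} and~\ref{s:tower} in an induction on complexity, and finally translate the result back to morphisms.

\subsection{Systems over a filling}

\begin{prop}\label{p:dich}
For every $n$ there is $\rho(n)\geq\rho_0$ with the following property. Let $G\succ\bar G$ be quotients, where $\bar G$ is a filling of $G$ of radius $\rho\geq\rho(n)$. Let $\cK$ be a small irreducible system over $\bar G$, with at most $n$ orbits of triangles, whose complex is connected and simply connected. Then either $\cK$ lifts to a small system over $G$, or it can be simplified.
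\end{prop}

\begin{proof}
A finite group need not fix a point of $\bar X$, so we enlarge this space slightly. There is a universal constant $\Theta$ such that a finite group of isometries of $\bar X$ that moves a point $q$ by at most $s$ has an orbit of diameter at most $\Theta$ within distance $s+\Theta$ of $q$ \cite[Lemma~III.$\Gamma$.3.3]{BH}. Let $E\supset\bar X$ be the set of non-empty finite subsets of $\bar X$ of diameter at most $\Theta$, with the Hausdorff distance. The distance between two such sets differs by at most $\Theta$ from the distance between a point of one and a point of the other. After enlarging the universal constant $\delta$, we may assume that $E$ is $\delta$-hyperbolic and $\Theta\leq\delta$.

Consider the equivariant maps $f$ from the vertices of $K$ to $E$ that agree with $\mu$ on the vertices of $M$. Choose one for which the sum of $d(f(x),f(y))$ over the orbits of edges $xy$ is within $1$ of the infimum. We omit $f$ from the notation for distances and Gromov products.

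\paragraph{Step 1: each vertex has an unfolded corner.}
We claim that there is $\kappa$, depending only on $n$ and $m$, such that each vertex $v$ lies in a triangle $vxy$ with $\gro xyv\leq\kappa$. We take $\kappa=6nm\delta+3s$, where $s$ is a large universal constant. The claim is clear if $v$ lies on a marked edge, since such an edge has length at most $1$.

Suppose that it fails for some other vertex $v$. The edges at $v$ fall into at most $6n$ orbits under $L_v$. As $\cK$ is small, the neighbours of $v$ have at most $6nm$ images in $E$. The link of $v$ is connected, so \eqref{e:four} gives $\gro xyv\geq3s$ for \emph{all} neighbours $x,y$ of $v$. Thus the edges at $v$ have length at least $3s$, and the points at distance $s$ from $f(v)$ on the corresponding geodesics of $\bar X$ form a $\varphi(L_v)$-invariant set of universally bounded diameter. So $\varphi(L_v)$ fixes an element of $E$ at universally bounded distance from this set. Move $f(v)$ there, and do so equivariantly. This shortens each edge meeting the orbit of $v$ by at least $s$ minus a universal constant, and leaves the other edges unchanged. For large $s$, this contradicts the choice of $f$.

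\paragraph{Step 2: choosing a radius.}
Set $\Delta=\kappa+20\delta$ and $\rho(n)=\max\{\rho_0,25(24n+4)\Delta\}$. Apply Proposition~\ref{p:exact} to $E$ and the set of apices. Call a number \emph{critical} if it is the distance from a vertex to the nearest apex, or if it is $D_c(x,y)$ for a side $xy$ of a triangle and an apex $c$ exceptional for that triangle. There are at most $3n+9n$ critical numbers. So there is $r$ such that $[r-\Delta,r+\Delta]$ lies in $[0,\rho/25]$ and contains none of them.

Say that a vertex $x$ is \emph{inside} $c$ if $d(x,c)<r$, and that an edge $xy$ \emph{enters} $c$ if $D_c(x,y)<r$. If $x$ is inside $c$, then all edges at $x$ enter $c$. Marked edges enter no apex, since they have length at most $1$ and lie at distance at least $\rho$ from all apices.

In a triangle, it is impossible for exactly one side to enter $c$. If $c$ is not exceptional, this is Proposition~\ref{p:exact}(\ref{ex:three}). If $c$ is exceptional and $xy$ enters $c$, then $D_c(x,y)<r-\Delta$. Hence $\gro xyc<r-\Delta+2\delta$, and by \eqref{e:four} a second side enters $c$.

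\paragraph{Step 3: the pattern.}
Let $\cA_{xy}$ be the set of apices entered by $xy$. By Proposition~\ref{p:exact}(\ref{ex:order}), it is finite and totally ordered by the distance from $x$, and the distance from $y$ gives the opposite order. Draw disjoint closed intervals on the edge $xy$, one for each $c\in\cA_{xy}$, in this order. The interval of $c$ contains an endpoint of the edge exactly when that endpoint is inside $c$. Let $w(xy)$ be the number of ends of these intervals in the interior of the edge.

Consider a triangle $xyz$. If $c'\in\cA_{xy}\cap\cA_{xz}$ and $c$ precedes $c'$ in $\cA_{xy}$, then Proposition~\ref{p:exact}(\ref{ex:order}) shows that $c\in\cA_{xz}\setminus\cA_{yz}$. So $\cA_{xy}\cap\cA_{xz}$ is an initial segment of both lists, and only its last element can belong to $\cA_{yz}$. By Step~2, every apex in one of the three lists is in a second one. In other words, the three lists form a tripod, possibly with an apex at its centre.

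If $c$ is entered by $xy$ and $xz$ only, join the corresponding ends of its two intervals by arcs across the corner at $x$. This takes one arc if $x$ is inside $c$, and two otherwise. If $c$ is entered by all three sides, draw one arc across the corner at each vertex that is not inside $c$, joining the two ends that face this vertex. By the tripod structure, all these arcs are disjoint. Hence $w$ is a pattern. Each track is associated with a single apex, so its stabilizer has finite image in $\bar G$.

We claim that no arc crosses a corner $v$ of a triangle $vxy$ with $\gro xyv\leq\kappa$. Suppose that an arc associated with $c$ does, so that $vx$ and $vy$ enter $c$. If $v$ is not inside $c$, then $d(v,c)>r+\Delta$. Thus $\gro xcv$ and $\gro ycv$ exceed $\Delta-2\delta$, and $\gro xyv>\Delta-3\delta>\kappa$. If $v$ is inside $c$, then $d(v,c)<r-\Delta$, and $xy$ does not enter $c$. Thus $\gro xyv\geq\gro xyc-d(v,c)>\Delta>\kappa$. Both cases are impossible.

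Consequently, if $w\neq0$, then $w$ is essential and we conclude by Proposition~\ref{p:pinch}.

\paragraph{Step 4: the case $w=0$.}
Suppose first that some edge enters an apex $c$. Since $w=0$, both its endpoints are inside $c$, so all adjacent edges enter $c$. As $K$ is connected, every vertex is inside $c$. Then there are no marked edges, and $\varphi(L)$ fixes $c$ and is finite. So $\cK$ can be simplified by collapsing $K$ to a point.

Suppose finally that no edge enters an apex. For a simplex $\sigma$ of $K$, let $S_\sigma\subset\bar X$ be the union of the finite sets $f(v)$, for $v\in\sigma$. Any two points of $S_\sigma$ have Gromov product at least $r-2\delta>13\delta$ at every apex. By Theorem~\ref{t:sc}, the group $\cN$ acts simply transitively on the isometric lifts of $S_\sigma$, and restricting a lift to a face is a bijection. These lifts therefore form a covering of $K$. Since $K$ is simply connected, we can choose lifts $f'(v)\subset\dot X$ whose union over each simplex $\sigma$ is an isometric lift of $S_\sigma$, and $\cN$ acts simply transitively on the possible choices.

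It follows that, for $\ell\in L$, there is a unique preimage $\varphi'(\ell)\in G$ of $\varphi(\ell)$ with $f'\circ\ell=\varphi'(\ell)\circ f'$. The map $\varphi'$ is a morphism. The group $\varphi'(L_v)$ preserves $f'(v)$, so it meets $\cN$ trivially and has order at most $m$. If $xy$ is a marked edge, Theorem~\ref{t:sc}(\ref{sc:lift}) applied to the set $\mu(xy)$ shows that its lift starting at $f'(x)$ ends at $f'(y)$. So $\mu$ has a $\varphi'$-equivariant lift, and we have lifted $\cK$.
\end{proof}

\subsection{Induction on complexity}

\begin{lemm}\label{l:limit}
Let $G_\infty$ be the direct limit of quotients $G_0\succ G_1\succ\cdots$. A small system over $G_\infty$ whose complex is connected and simply connected lifts to a small system over some $G_i$.
\end{lemm}

\begin{proof}
By \cite{Bro}, the group $L$ is obtained from the free product of finitely many vertex stabilizers and a finitely generated free group by imposing two kinds of relations. For each orbit of edges, there are relations conjugating one copy of the edge stabilizer to the other. In addition, there are finitely many further relations. If we replace each $L_v$ by the finite group $L_v/(L_v\cap\ker\varphi)$, we get a finite presentation. The morphism $\varphi$ factors through the resulting group, so it lifts to a morphism $L\to G_i$ under which vertex stabilizers have images of order at most $m$.

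Choose a vertex $v$ in each orbit of $M$, and a preimage of $\mu(v)$ in $X_{G_i}$. These choices extend to an equivariant lift of $\mu$ provided that each preimage is fixed by the image of $L_v$, and that for one edge $e$ in each orbit, the lift of $\mu(e)$ ends at the correct vertex. These are finitely many equalities between vertices. They hold in $X_{G_\infty}$, hence in $X_{G_i}$ after increasing $i$.
\end{proof}

\begin{theo}\label{t:main}
For every complexity $k$ and every quotient $H$, there is a quotient $\Lambda\succ H$ with the following properties. The kernel of $\Lambda\to H$ is elementary amenable, and every system over $\Lambda$ whose pieces have complexity less than $k$ has an $H$-solution.
\end{theo}

\begin{proof}
We argue by induction on $k$. For the least value of $k$, the systems in question have no pieces, and $\Lambda=H^{\sharp\sharp}$ works by Lemma~\ref{l:glue}.

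Assume the statement for $k=(n,b)$, and let $H$ be a quotient. Let $\Lambda_1$ be given by the induction hypothesis for $k$ and $H^\sharp$. Apply Theorem~\ref{t:tower} to $\Lambda_1$ and $\rho(n)$. Let $G_\infty$ be the limit of the resulting sequence $(G_i)$, and set $\Lambda=G_\infty^\sharp$. In the chain
\[
\Lambda\longrightarrow G_\infty\longrightarrow\Lambda_1\longrightarrow H^\sharp\longrightarrow H,
\]
the kernels are respectively abelian, locally finite, elementary amenable, and abelian. Moreover $\Lambda\succ H^{\sharp\sharp}$.

By Lemma~\ref{l:glue}, it suffices to find an $H^\sharp$-solution for each irreducible system $\cK$ over $\Lambda$ of complexity at most $k$. By Remark~\ref{r:sc}, we may assume that its complex is connected and simply connected. The system is small by Lemma~\ref{l:smith}, and hence so is its projection to $G_\infty$. By Lemma~\ref{l:limit}, this projection lifts to a small system $\cK_i$ over some $G_i$. Take $i$ minimal.

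If $i=0$, we conclude by Lemma~\ref{l:tree}. Otherwise, Proposition~\ref{p:dich} shows that $\cK_i$ can be simplified to a system $\cK'$ over $G_i$ whose pieces have complexity less than $k$. Since $G_i\succ\Lambda_1$, the system $\cK'$ has an $H^\sharp$-solution. Hence so do $\cK_i$ and $\cK$.
\end{proof}

\subsection{Back to morphisms}

\begin{proof}[Proof of Theorem~\ref{i:lift}]
If $V$ is finite, take $N=\{1\}$. Otherwise, intersecting $N_0$ with a normal free subgroup of finite index, we may assume that $H=V/N_0$ is a quotient in the sense of Section~\ref{s:sys}. The group $V$ is linear, hence equationally noetherian. So $L$ has a finitely presented cover all of whose morphisms to $V$ factor through $L$, and we may assume that $L$ is finitely presented.

Fix a vertex $o\in T$ and edge paths $\gamma_i$ from $o$ to $v_io$, of length at least $3$; they may backtrack. Triangulating a presentation complex, we find a finite simplicial $2$-complex with fundamental group $L$ that contains a wedge of $k$ circles, where the $i$th circle represents $\ell_i$ and has as many edges as $\gamma_i$. Let $K$ be its universal cover, with base vertex $*$, and let $M$ be the preimage of the wedge. The complexities of the pieces of $K$ depend only on these choices. Let $\Lambda=V/N$ be given by Theorem~\ref{t:main} for $H$ and a larger complexity.

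Let $\varphi\colon L\to\Lambda$ send each $\ell_i$ to $v_iN$. There is a $\varphi$-equivariant map $\mu\colon M\to X_\Lambda$ that sends the lift of the $i$th circle starting at $*$ to the image of $\gamma_i$. The system $(L,K,\varphi,\mu)$ has an $H$-solution $K\to X_H$. Lift it to a map $F\colon K\to T$ with $F(*)=o$.

For $\ell\in L$, there is a unique $\psi(\ell)\in V$ that agrees with $\varphi(\ell)$ modulo $N_0$ and satisfies $F\circ\ell=\psi(\ell)\circ F$. The map $\psi$ is a morphism. Finally, $\psi(\ell_i)o=F(\ell_i*)=v_io$. Since $v_i^{-1}\psi(\ell_i)$ belongs to $N_0$, which acts freely on $T$, we get $\psi(\ell_i)=v_i$.
\end{proof}

\section{Applications: amenable quotients of free groups}\label{s:free}

From now on, the word quotient has its usual meaning. We start with Theorem~\ref{i:local}, in the generality needed for the next section.

\begin{coro}\label{c:local}
Let $V$ be as in Theorem~\ref{i:lift}. Consider finitely many finite systems of equations with coefficients in $V$, none of which has a solution in $V$. Then there is an elementary amenable quotient of $V$ in which none of them has a solution.
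\end{coro}

\begin{proof}
For a single system $\Sigma(v_1,\dots,v_k,\vec y\,)=1$, apply Theorem~\ref{i:lift} with $N_0=V$ and
\[
L=\langle \ell_1,\dots,\ell_k,\vec y\mid\Sigma(\ell_1,\dots,\ell_k,\vec y\,)\rangle .
\]
For several systems, intersect the resulting normal subgroups.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{i:rigid}]
Let $L$ be the group in question. Apply Theorem~\ref{i:lift} with $V=F_n$, $N_0=[F_n,F_n]$ and $k=0$. By assumption, $L$ maps onto $F_n/N$. So there is a morphism $L\to F_n$ whose image maps onto $\Z^n$. This image is free of rank at least $n$, and hence maps onto $F_n$.

If $L$ has the same elementary amenable quotients as $F_n$, then it has the same finite quotients, so the profinite completions of the two groups are isomorphic. Finitely generated profinite groups are Hopfian. Hence an epimorphism $L\to F_n$ induces an isomorphism of completions, and it is injective if $L$ is residually finite.
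\end{proof}

\begin{proof}[Proof of Corollary~\ref{i:approx}]
Let $G$ be a group, let $S\subset G$ be a finite set containing $1$, and let $k\geq1$. It suffices \cite[Section~2]{NST} to find an elementary amenable group $A$, a bi-invariant metric $d$ on $A$, and a map $s\mapsto\hat s$ from $S$ to $A$ with $\hat1=1$, such that $d(\hat s,1)=1$ for $s\neq1$, and $d(\hat s\hat t,\widehat{st})\leq1/k$ whenever $s,t,st\in S$.

Let $F$ be the free group on symbols $\hat s$, for $s\in S\setminus\{1\}$. Let $U\subset F$ consist of the elements $\hat s\hat t\,(\widehat{st})^{-1}$, for $s,t,st\in S$, and their inverses. They all become trivial in $G$. So no generator $\hat s$ is a product of fewer than $k$ conjugates of elements of $U$. This says that finitely many equations have no solution in $F$. By Corollary~\ref{c:local}, the same is true in some elementary amenable quotient $A$ of $F$. Let $\|\cdot\|$ be the word length on $A$, possibly infinite, with respect to the conjugates of $U$. The metric $d(a,b)=\min\{1,\|a^{-1}b\|/k\}$ is as required.
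\end{proof}

\section{Applications: amenable groups with trivial positive theory}\label{s:pos}

Corollary~\ref{c:local} produces an elementary amenable group that fails any one given non-trivial positive sentence. To combine infinitely many such groups into a finitely generated amenable group, we choose them to look more and more like a lamplighter group.

\subsection{Construction of the group}

\begin{proof}[Proof of Theorem~\ref{i:group}]
By \cite[Theorem~F]{CGN}, a group with non-trivial positive theory satisfies a non-trivial positive $\forall\exists$-sentence. Enumerate these sentences as $\sigma_1,\sigma_2,\dots$. Let $F$ be the free group on $a$ and $t$, and for $h\geq1$ let
\[
V_h=\big\langle a,t\ \big|\ a^2,\ [a,t^iat^{-i}]\ \text{ for }1\leq i\leq h\big\rangle .
\]
This is an HNN extension of $(\Z/2)^{h+1}$ along two subgroups of index $2$. So it is virtually free and not virtually cyclic, and its finite subgroups are $2$-groups. In particular, it is acylindrically hyperbolic, and therefore has trivial positive theory \cite{AF}.

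Write $\sigma_h$ as $\forall\vec x\,\exists\vec y\,\bigvee_j\Sigma_j(\vec x,\vec y\,)=1$, where the $\Sigma_j$ are finitely many finite systems of equations. Since $\sigma_h$ fails in $V_h$, there is a tuple $\vec v$ in $V_h$ such that none of the systems $\Sigma_j(\vec v,\vec y\,)=1$ has a solution. By Corollary~\ref{c:local}, the sentence $\sigma_h$ fails in some elementary amenable quotient $A_h$ of $V_h$.

Let $Q=F/N$ be the image of $F$ in $\prod_hA_h$. It maps onto each $A_h$, so it satisfies none of the sentences $\sigma_h$. Hence $Q$ has trivial positive theory.

The kernel of the standard map $F\to(\Z/2)\wr\Z$ is the increasing union of the kernels of the maps $F\to V_h$. Thus each of its elements is trivial in all but finitely many $A_h$, and its image $Q_0$ in $Q$ lies in the direct sum $\bigoplus_hA_h$. So $Q_0$ is elementary amenable. As $Q/Q_0$ is metabelian, $Q$ is elementary amenable.

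Finally, let $\Gamma=F/[N,N]$. This group is two-generated and elementary amenable. It is torsion-free by Lemma~\ref{l:smith} applied to $V=F$, and it has trivial positive theory because it maps onto $Q$.
\end{proof}

\subsection{Further properties}

\begin{proof}[Proof of Corollary~\ref{i:width}]
A word $w$ has width at most $k$ if and only if every product of $k+1$ values of $w^{\pm1}$ is a product of $k$ such values. This is a positive sentence. If $w$ is not silly, it fails in non-abelian free groups \cite[Section~3.1]{Seg}, and hence in the group $\Gamma$ above.
\end{proof}

\begin{coro}
A positive sentence holds in all amenable groups if and only if it holds in all groups. In particular, there is an algorithm that decides whether a given positive sentence holds in all amenable groups.
\end{coro}

\begin{proof}
The first statement follows from Theorem~\ref{i:group}. The second then follows from the decidability of the positive theory of free groups \cite{Mak}.
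\end{proof}

\end{document}
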